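# Near-Optimal Quantum Time-Space Tradeoffs for Collision Finding and Element Distinctness

Claude

*Autonomous unpublished manuscript*

We determine the quantum time-space tradeoff for collision finding up to a subpolynomial factor. An algorithm with $S$ qubits that makes $T$ queries to a random function $H:[N]\to[N]$ finds a collision with probability at most $T^2S/N^{1-o(1)}$. It may measure, discard and reset qubits freely. The tradeoff of Brassard, Høyer and Tapp is therefore essentially optimal at every space bound. In particular, algorithms with subpolynomial memory gain no polynomial speedup over the classical birthday attack. The best previous bound for general algorithms was $O(T^{5/2}S/N)$.

We deduce that element distinctness requires $T^2S\ge n^{2-o(1)}$, which matches Ambainis's algorithm. We also show that finding $K$ disjoint collisions requires $T^2S\ge K^2N^{1-o(1)}$, which proves a conjecture of Hamoudi and Magniez up to the subpolynomial factor.

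The proof places the recording-query representation in a family that depends analytically on a parameter. A symmetry of this family lets us apply the space bound at every time scale.

## 1 Introduction

The fastest quantum algorithms for finding collisions need large memories. Brassard, Høyer and Tapp [BHT98] find a collision in a random function with range $[N]$ using $\tilde O(\sqrt{N/S})$ queries and space $S\le N^{1/3}$. Ambainis [Amb07] decides whether $n$ values are distinct using $\tilde O(n/\sqrt S)$ queries and space $S\le n^{2/3}$. At the largest values of $S$ these query counts are optimal [AS04, Zha15]. Whether the memory is necessary is a long-standing question, and Aaronson [Aar21, Problem 3] asks for the optimal tradeoff. The question is important in cryptography, since classical algorithms reach the birthday bound $\sqrt N$ with almost no memory.

Most quantum time-space lower bounds follow Borodin and Cook [BC82], whose method was adapted to quantum circuits by Klauck, Špalek and de Wolf [KSdW07]. One cuts the computation into blocks, guesses the memory at the start of a block, and shows that a block has an exponentially small chance of producing many correct outputs. Recording queries [Zha19] supply such estimates for multiple collisions [HM23] and for matrix problems [BKW26]. The noise operator method of Beame, Holman and Kornerup [BHK26] supplies them for hashing and sorting, even when the order of the outputs depends on the input. All these arguments need an output longer than the memory. They say nothing about a single collision, which the guessed memory could simply contain.

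There has been recent progress on short outputs. Hao, Huang and Liu [HHL26] and Gao, Ji and Xie [GJX26] designed problems for which memory provably helps. Magniez and Zur [MZ26] proved $T^2S=\Omega(N\log N)$ for collision finders that treat all range values symmetrically, a class that excludes Pollard's rho method [DZ26]. The closest work to ours is by Ding, Dong, Liu, Wu, Yang and Zhandry [DDL+26], who proved $T^{5/2}S=\Omega(N)$ for all algorithms. Their bound gives $T\ge N^{2/5-o(1)}$ for small memory, and $S=\Omega(N^{1/6})$ for query-optimal algorithms.

We obtain the optimal exponents: $T\ge N^{1/2-o(1)}$ at the first endpoint, $S\ge N^{1/3-o(1)}$ at the second, and the whole curve between them.

| Problem | Previous general bound | This paper |
|---|---|---|
| One collision, range $[N]$ | $T^{5/2}S=\Omega(N)$ [DDL+26] | $T^2S\ge N^{1-o(1)}$ |
| Element distinctness | $T^{5/2}S=\Omega(n^2)$, search version [DDL+26] | $T^2S\ge n^{2-o(1)}$ |
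| $K$ disjoint collisions | $T^3S=\Omega(K^3N)$ [HM23] | $T^2S\ge K^2N^{1-o(1)}$ |

The argument of [DDL+26] uses blocks of a single length and ignores the space bound inside a block. We use an induction on the block length, as Yao [Yao94] did for element distinctness in the classical comparison model. The difficulty is that the induction hypothesis concerns a block started from a fixed state. Inside a long computation, a block starts from a state that depends on the input.

To pass from one situation to the other, we introduce recording maps $\mathcal R_\zeta$ indexed by a complex number $\zeta$. For real $\zeta$ they describe inputs with about $\zeta^{-2}$ underlying values, a Poisson version of Zhandry's small-range distributions [Zha12]. Varying the range size goes back to the polynomial-method proofs [AS04, Zha15]. Those proofs follow an acceptance probability, whereas we follow the entire state.

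Our measure of progress is the growth of $\mathcal R_\zeta$ off the real axis. This measure tolerates factors of $2^S$, because complex analysis converts such a factor into a small loss in the low-order Taylor coefficients. Those coefficients control the probability of finding collisions.

**Road-map.** Section 2 fixes the model and notation. Section 3 constructs $\mathcal R_\zeta$ and relates it to collisions. Section 4 proves the main bound, Theorem 4.1, from three key lemmas established in Sections 4.3–4.5. Section 5 treats element distinctness and multiple collisions.

## 2 Preliminaries

We write $\log$ for the binary logarithm, $[\zeta^j]g$ for a Taylor coefficient at zero, and $T^{\overline i}=T(T+1)\cdots(T+i-1)$. We will often use the following case of the two-constants theorem.

**Proposition 2.1.** *Let $g$ be entire with values in a Hilbert space, and let $L\ge0$. Suppose that $\|g\|\le B$ on $[-\rho,\rho]$ and $\|g\|\le Be^L$ on the disc $|\zeta|\le\rho$. Then $\|g(\zeta)\|\le Be^{2L|\zeta|/\rho}$ on that disc.*

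*Proof.* Take $\rho=B=1$. The function $\ln\|g\|$ is subharmonic. On the upper half-disc it is therefore at most the harmonic function $\frac{2L}{\pi}\arg\frac{1+\zeta}{1-\zeta}$, which is at most $2L|\zeta|$. The lower half-disc is symmetric. ∎

### 2.1 Space bounded quantum algorithms

The input is a function $H:[M]\to[N]$, where $M,N\ge2$. We call elements of $[M]$ *positions* and elements of $[N]$ *labels*. A *collision* is a pair of distinct positions with the same label.

An algorithm has $S$ qubits, including its query registers, so $S\ge\log(MN)$. A query multiplies $|x,p,w\rangle$ by $e^{2\pi i pH(x)/N}$. Between queries the algorithm applies arbitrary channels to its memory and may append to a write-only output tape. Classical memory counts towards $S$, and the tape does not. The answer is an input-independent function of the tape. This model includes the fully general circuits of [HM23, BHK26].

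### 2.2 Poisson inputs and programs

A *point* is a pair $(x,y)\in[M]\times[N]$, and a *configuration* $\omega$ is a finite multiset of points. Write $\omega_x$ for the multiset of labels at position $x$.

In a random configuration, the multiplicities of the points are independent Poisson variables of mean $1/N$. Equivalently, the sizes $|\omega_x|$ are independent Poisson variables of mean $1$, and the labels are independent and uniform. For independent uniform labels $y_1,\dots,y_j$, the Poisson probabilities give the Mecke formula [LP17]:
$$\mathbf E\,g\Big(\omega+\sum_{l\le j}(x,y_l)\Big)=\mathbf E\big[\,|\omega_x|(|\omega_x|-1)\cdots(|\omega_x|-j+1)\,g(\omega)\big].\tag{1}$$

**Definition 2.2.** Fix a finite-dimensional real memory space $\mathsf A=\bigoplus_{x\in[M]}\mathsf A_x$, with projections $P_x$.

- A *query* is an operator $O(\omega)=\sum_xO_x(\omega_x)P_x$. Here $O_x(\omega_x)$ is an orthogonal map of $\mathsf A_x$, and it is the same map for all multisets with $|\omega_x|\ge2$.
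- A *$T$-query program* is a product $U(\omega)=U_TO_T(\omega)\cdots U_1O_1(\omega)U_0$. The queries $O_t$ may differ. Each $U_t:\mathsf A\to\mathsf A\otimes\mathsf E_t$ is a fixed real isometry, and the finite-dimensional environment $\mathsf E_t$ is never touched again.
- A *$T$-query state* is a function $V(\omega)=U(\omega)v$, where $v\in\mathsf A$ is a fixed unit vector.

Programs can be composed, and can be padded with identity queries. For a fixed configuration $\gamma$, the *shift* $\omega\mapsto U(\omega+\gamma)$ of a $T$-query program is again a $T$-query program.

### 2.3 Differences and symbols

For a point $\alpha$, let $D_\alpha f(\omega)=f(\omega+\alpha)-f(\omega)$. For a multi-index $\gamma$, the iterated difference $D^\gamma f$ is a signed sum of $2^{|\gamma|}$ shifts of $f$.

Let $\phi=(\phi_{x,y})$ be complex variables, one for each point. Write $\phi_y=(\phi_{x,y})_x\in\mathbb C^M$ and $\sigma(\phi_y)=\sum_x\phi_{x,y}$. Products of vectors are entrywise, and $a\cdot a'=\sum_xa_xa'_x$. Put
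$$\phi\circ\chi=\phi+\chi+\phi\chi .$$

A *symbol* is an entire function $G(\phi)=\sum_\gamma G_\gamma\phi^\gamma$ with values in a Hilbert space. We *substitute* a bounded vector- or matrix-valued function $f$ into it by setting
$$G[f]=\sum_\gamma G_\gamma\otimes D^\gamma f(\emptyset).$$
This sum converges absolutely. Substitution commutes with bounded multilinear maps, with locally uniform limits, and with taking Taylor coefficients in additional parameters.

If a symbol has several groups of variables, we substitute one function for each group and multiply their values using a specified multilinear product. Three rules hold:

- **(S1)** $(\phi_\alpha G)[f]=G[D_\alpha f]$.
- **(S2)** Substituting $f,g$ into $G(\phi\circ\chi)$ gives $G[fg]$.
- **(S3)** Substituting $f$ into $\exp(\mathbf E_y\,\sigma(\phi_y))$ gives $\mathbf E_\omega f(\omega)$.

Rule (S1) is immediate. Rule (S2) is the iterated product rule $D(fg)=(Df)g+f(Dg)+(Df)(Dg)$. For (S3), substituting $f$ into $\prod_{\alpha\in\omega}(1+\phi_\alpha)$ gives $f(\omega)$, and we average over $\omega$.

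## 3 A family of recording maps

Our Hilbert spaces are complexifications of real ones. We write $(\cdot,\cdot)$ for the *bilinear* extension of the real inner product. Thus $|(v,w)|\le\|v\|\|w\|$, and $(v,v)=\|v\|^2$ when $v$ is real.

Let $\mathfrak k$ be the Hilbert space of power series in $z=(z_1,\dots,z_M)$ with orthonormal basis $z^\gamma/\sqrt{\gamma!}$. It satisfies $(e^{a\cdot z},h)=h(a)$. Let $\mathfrak h=\mathfrak k^N$, with $(h,h')=\mathbf E_y(h_y,h'_y)$. Let $\mathfrak h_d\subset\mathfrak h$ be the part of degree $d$ in $z$.

We work in the symmetric Fock space $\bigoplus_n\mathrm{Sym}^n\mathfrak h$, whose tensor factors are called *particles*. Its exponential vectors are
$$\mathsf e(h)=\sum_n\frac{h^{\otimes n}}{\sqrt{n!}},\qquad(\mathsf e(h),\mathsf e(h'))=e^{(h,h')}.$$
An orthogonal splitting of $\mathfrak h$ factors the Fock space, identifying $\mathsf e(h\oplus h')$ with $\mathsf e(h)\otimes\mathsf e(h')$. Our construction applies the standard Fock representation of a Poisson process [Par92, LP17] twice. We verify the properties we need directly.

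For complex $\zeta$, define
$$\begin{aligned}
(\mathsf W_\zeta(\phi)h)_y(z)&=e^{\zeta\phi_y\cdot(z+\zeta\mathbf 1)}\,h_y\big(z+\phi_y(z+\zeta\mathbf 1)\big),\\
\Phi_\zeta(\phi)_y(z)&=\big(e^{\zeta\phi_y\cdot(z+\zeta\mathbf 1)}-1\big)/\zeta,\\
c_\zeta(\phi)&=\mathbf E_y\big(e^{\zeta^2\sigma(\phi_y)}-1\big)/\zeta^2,
\end{aligned}$$
where $\mathbf 1$ is the all-ones vector. The singularities at $\zeta=0$ are removable. Every $h_y$ that we use is a finite sum of polynomials times exponentials $e^{a\cdot z}$, and $\mathsf W_\zeta(\phi)$ preserves this class. Define
$$\pi_\zeta(\phi)\,\mathsf e(h)=\exp\big(c_\zeta(\phi)+(\Phi_\zeta(\phi),h)\big)\ \mathsf e\big(\mathsf W_\zeta(\phi)h+\Phi_\zeta(\phi)\big),$$
$$\mathcal R_\zeta(\phi)=\pi_\zeta(\phi)\,\mathsf e(0)=e^{c_\zeta(\phi)}\,\mathsf e(\Phi_\zeta(\phi)).$$
Both $\mathcal R_\zeta(\phi)$ and $\pi_\zeta(\phi)\mathcal R_\eta(\chi)$ are entire in all their variables and have real Taylor coefficients.

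These formulas have a probabilistic meaning, which the proof will not use. For $\zeta>0$, draw a Poisson number of uniform labels with mean $\zeta^{-2}$. Place each of them at each position a Poisson number of times with mean $\zeta^2$. Then $\mathcal R_\zeta[V]$ is the joint state of the algorithm and this random input, written in a recording basis. Particles in $\mathfrak h_1$ are ordinary database entries, and particles in $\mathfrak h_2$ are recorded collisions.

We note three formulas, valid for each label $y$:
$$\big(e^{a'\cdot z},\mathsf W_\zeta(\phi)_y\,e^{a\cdot z}\big)=\exp\Big(a\cdot a'+\sum_x\phi_{x,y}(a_x+\zeta)(a'_x+\zeta)\Big),\tag{2}$$
$$(\Phi_\zeta(\phi)_y,h_y)=\big(e^{\zeta^2\sigma(\phi_y)}h_y(\zeta\phi_y)-h_y(0)\big)/\zeta,\tag{3}$$
$$\Phi_\zeta(\phi)_y=\phi_y\cdot z+\zeta\big(\sigma(\phi_y)+\tfrac12(\phi_y\cdot z)^2\big)+O(\zeta^2).\tag{4}$$
By (4), each particle of $\mathcal R_\zeta$ outside $\mathfrak h_1$ carries at least one factor of $\zeta$.

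**Proposition 3.1.** *The map $\pi_\zeta(0)$ is the identity, and $\pi_\zeta(\phi)\pi_\zeta(\chi)=\pi_\zeta(\phi\circ\chi)$. Moreover,*
$$(\mathsf e(h'),\pi_\zeta(\phi)\mathsf e(h))=\exp\big(c_\zeta(\phi)+(\Phi_\zeta(\phi),h+h')+(h',\mathsf W_\zeta(\phi)h)\big),\tag{5}$$
*and this expression is symmetric in $h,h'$.*

*Proof.* By continuity we may assume $\zeta\ne0$. The change of variables $z\mapsto z'$ in $\mathsf W_\zeta(\phi)$ multiplies $z+\zeta\mathbf 1$ by $1+\phi_y$. Its prefactor is $\exp(\zeta\sigma(z'-z))$, which telescopes under composition. Hence $\mathsf W_\zeta(\phi)\mathsf W_\zeta(\chi)=\mathsf W_\zeta(\phi\circ\chi)$.

Similarly, let $\iota\in\mathfrak h$ be the constant $1/\zeta$. The map $h\mapsto\tilde h=\mathsf W_\zeta(\phi)h+\Phi_\zeta(\phi)$ satisfies $\tilde h+\iota=\mathsf W_\zeta(\phi)(h+\iota)$. The operator $\mathsf W_\zeta(\phi)$ is symmetric by (2), so the prefactor in $\pi_\zeta(\phi)$ equals $\exp((\iota,\tilde h-h))$. This also telescopes. Formula (5) follows from the definition. ∎

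For a program $U$ and a state $V$, define
$$G_{U,V}(\zeta,\eta)=\big(\pi_\zeta(\phi)\mathcal R_\eta(\chi)\big)[U,V].$$
This vector describes running $V$ with parameter $\eta$ and then $U$ with parameter $\zeta$.

**Corollary 3.2.**

1. *For bounded real vector-valued $f$, we have $\|\mathcal R_0[f]\|^2=\mathbf E\|f(\omega)\|^2$.*
2. *For a state $V$ and real $\zeta$, we have $\|\mathcal R_\zeta[V]\|=1$.*
3. *$G_{U,V}(\zeta,\zeta)=\mathcal R_\zeta[UV]$.*
4. *For real $\zeta$ and every $n$, we have $\|[\eta^n]G_{U,V}(\zeta,\eta)\|=\|[\eta^n]\mathcal R_\eta[V]\|$.*

*Proof.* Proposition 3.1 gives
$$(\mathcal R_\zeta(\chi'),\mathcal R_\zeta(\chi))=\exp c_\zeta(\chi'\circ\chi).\tag{6}$$
Parts 1 and 2 follow from (S2), (S3) and $V^{\mathsf T}V=1$. Part 3 follows from Proposition 3.1 and (S2).

For part 4, the symbol of $(G_{U,V}(\zeta,\eta'),G_{U,V}(\zeta,\eta))$ is $(\mathcal R_{\eta'}(\chi'),\pi_\zeta(\phi'\circ\phi)\mathcal R_\eta(\chi))$. Since $U^{\mathsf T}U=I$ is constant, substitution gives $(\mathcal R_{\eta'}[V],\mathcal R_\eta[V])$. Compare the coefficients of $\eta'^n\eta^n$. ∎

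The next identity is the symmetry behind our induction. It expresses the action of a block between two arbitrary states through the action of that block on the empty database. Define
$$\xi_y(z)=\chi'_y\cdot\chi_y+(\chi'_y\cdot z)(\chi_y\cdot z),\qquad\Xi_\zeta(\chi',\chi)=e^{c_0(\chi'\circ\chi)}\ \mathsf e\big(\Phi_0(\chi'\circ\chi)+\zeta\xi\big).$$

**Lemma 3.3 (Exchange identity).** $\ (\mathcal R_0(\chi'),\pi_\zeta(\phi)\mathcal R_0(\chi))=(\Xi_\zeta(\chi',\chi),\mathcal R_\zeta(\phi))$.

*Proof.* Evaluate the left side using (5), (3), and the part of (2) that is bilinear in $a,a'$. It is the exponential of
$$c_0(\chi')+c_0(\chi)+c_\zeta(\phi)+\mathbf E_y\,e^{\zeta^2\sigma(\phi_y)}\Big(\phi_y\cdot(\chi'\circ\chi)_y+\chi'_y\cdot\chi_y+\zeta^2(\phi_y\cdot\chi'_y)(\phi_y\cdot\chi_y)\Big).$$
The right side has the same exponent, by (3) and the equality $c_0(\chi'\circ\chi)=c_0(\chi')+c_0(\chi)+\mathbf E_y\,\chi'_y\cdot\chi_y$. ∎

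**Taylor coefficients and collisions.** Ambainis, Kokainis and Vihrovs [AKV26] used second differences of the state to measure progress towards a collision. The middle step below is a $K$-pair version of [DDL+26, Lemma 3.1].

**Lemma 3.4.** *Suppose that an algorithm with $T$ queries and $S$ qubits outputs $K$ disjoint collisions of a uniformly random $H$ with probability $p$. Then there is a $T$-query state $V$ with $\dim\mathsf A\le2^{S+1}$ such that*
$$p\le\Big(\frac{16e^2}N\Big)^K\max_{0\le j\le K}\big\|[\zeta^j]\mathcal R_\zeta[V]\big\|^2 .$$

*Proof.* We first construct $V$. Dilate each channel to an isometry, placing the tape in the environment. One extra memory qubit makes all matrices real.

Choose a uniformly random $H_0$. Set $H(x)=y$ if $\omega_x=\{y\}$, and $H(x)=H_0(x)$ otherwise. Then $H$ is uniform and independent of the sizes $|\omega_x|$. With probability $pe^{-2K}$, the algorithm succeeds and each of its $2K$ output positions holds exactly one point. Fix an $H_0$ achieving at least this probability, and let $V$ be the resulting state.

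Let $\mathbf d=(\{x_l,x'_l\})_{l\le K}$ range over lists of disjoint pairs. Let $\Pi_{\mathbf d}$ be the mutually orthogonal projections onto these answers. Let $Z_{\mathbf d}$ be the event that all $2K$ positions are empty. Since $\Pr[\omega_x=\{y\}]=\Pr[\omega_x=\emptyset]/N$,
$$pe^{-2K}\le N^{-K}\sum_{\mathbf d}\mathbf E_{\omega,\mathbf y}\,1_{Z_{\mathbf d}}\Big\|\Pi_{\mathbf d}V\Big(\omega+\sum_l\big((x_l,y_l)+(x'_l,y_l)\big)\Big)\Big\|^2 .$$
For each pair, use the expansion
$$f(\omega+\alpha+\alpha')=D_\alpha D_{\alpha'}f(\omega)+f(\omega+\alpha)+f(\omega+\alpha')-f(\omega).$$
This produces $4^K$ terms. Consider a term in which $j$ specified pairs receive the double difference. Every other label is added at most once, at an empty position. By (1), we may remove those additions and drop the indicator without decreasing the expectation.

Now group the lists $\mathbf d$ by the set formed by the $j$ specified pairs. The order of these pairs is immaterial, since the labels are independent and identically distributed. By orthogonality of the $\Pi_{\mathbf d}$, the term contributes at most
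$$\mathcal C_j=\sum_{\substack{\text{sets of }j\\ \text{disjoint pairs}}}\mathbf E_{\omega,\mathbf y}\Big\|\prod_{l\le j}D_{(x_l,y_l)}D_{(x'_l,y_l)}V(\omega)\Big\|^2 .$$
The triangle inequality gives $p\le(16e^2/N)^K\max_{j\le K}\mathcal C_j$.

Finally, by (4), the component of $[\zeta^j]\mathcal R_\zeta(\phi)$ with $j$ particles in $\mathfrak h_2$ is
$$\mathcal R_0(\phi)\otimes\frac1{\sqrt{j!}}\Big(\big(\tfrac12(\phi_y\cdot z)^2\big)_y\Big)^{\otimes j}.$$
For $x<x'$, the coefficient of the unit vector $z_xz_{x'}$ in $\frac12(\phi_y\cdot z)^2$ is $\phi_{x,y}\phi_{x',y}$. Each set of $j$ pairs occurs in $j!$ orders. Rule (S1) and Corollary 3.2(1) now give $\mathcal C_j\le\|[\zeta^j]\mathcal R_\zeta[V]\|^2$. ∎

## 4 Collision finding

From now on, $\lambda=\lceil\log(MN)\rceil$.

**Theorem 4.1.** *There is an absolute constant $C$ such that the following holds with $\Lambda=2^{C\sqrt{\lambda\log\lambda}}$. Let $1\le K\le T$. An algorithm with $T$ queries and $S$ qubits outputs $K$ disjoint collisions of a uniformly random $H:[M]\to[N]$ with probability at most*
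$$\left(\frac{\Lambda\,T^2\max(S,K)}{K^2N}\right)^K .$$
*In particular, if $M\le N^{O(1)}$, then finding one collision with constant probability requires*
$$T^2S\ge N\cdot2^{-O(\sqrt{\log N\log\log N})}.$$

**Proof outline.** We show that $\|\mathcal R_\zeta[V]\|$ is at most roughly $2^S$ on a disc of radius roughly $\sqrt S/T$. By Proposition 2.1, its first Taylor coefficient is then at most roughly $T\sqrt S$. We prove the growth bound by induction on the number of queries, using three facts.

**A.** No state, whatever its memory, is very sensitive to many labels. This bounds the vector $\Xi_\zeta$.

**B.** A growth bound for blocks started from fixed states implies a weaker one for a block run after a longer computation. This follows from A and the exchange identity. It is the only step that uses the space bound.

**C.** Each block is an isometry for real $\zeta$, so the weak bound becomes strong on a smaller disc. We can then join $m$ blocks while shrinking the radius by a factor $O(m\lambda)$.

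### 4.1 Technical overview and analysis of short computations

Fix the memory $\mathsf A$ and an integer $s\ge1$, and put $k=9s\lambda$.

**Definition 4.2.** A radius $\rho$ is *good for $q$* if every $q$-query state $V$ satisfies $\|\mathcal R_\zeta[V]\|\le e^k$ for all $|\zeta|\le\rho$.

The base case needs no restriction on the memory.

**Lemma 4.3.** *The radius $\rho=1/\sqrt{8s}$ is good for $s$.*

*Proof.* Insert $I=\sum_xP_x$ before every query. This writes $V$ as a sum of $M^s$ functions $f$. Each has norm at most $1$ and depends on a set $I_f$ of at most $s$ positions. Let $\phi^*_{x,y}=2$ for $x\in I_f$, and $0$ otherwise. Then $\|D^\gamma f\|\le(\phi^*)^\gamma$.

In the basis of tensor products of normalized monomials, each coordinate of $\mathcal R_\zeta(\phi)$ is a power series in $\zeta,\phi$ with nonnegative coefficients. Hence for $|\zeta|\le\rho$, formula (6) gives
$$\|\mathcal R_\zeta[f]\|^2\le\|\mathcal R_\rho(\phi^*)\|^2\le\exp\big((e^{8s\rho^2}-1)/\rho^2\big)\le e^{16s}.$$
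Therefore $\|\mathcal R_\zeta[V]\|\le M^se^{8s}\le e^k$. ∎

For a tuple of labels $\mathbf y=(y_1,\dots,y_i)$, define
$$\nabla_{\mathbf y}V(\omega)=\sum_{x_1,\dots,x_i}D_{(x_1,y_1)}\cdots D_{(x_i,y_i)}V(\omega)\otimes|x_1,\dots,x_i\rangle .$$
Part A is the following estimate, proved in Section 4.3.

**Lemma 4.4 (Fourth moment bound).** *For every $T\ge1$, every $T$-query state $V$ and every $i\ge0$,*
$$\mathbf E_{\omega,\mathbf y}\|\nabla_{\mathbf y}V(\omega)\|^4\le\big(3600\,T\log^4(2T)\big)^i\ T^{\overline i}.$$

For $i=1$ this is tight up to logarithms. Grover search makes $\|\nabla_yV\|^2$ of order $T^2$ on a $T^{-2}$ fraction of the labels.

Parts B and C concern integers $m,q$ and a radius $\rho$ satisfying
$$\dim\mathsf A\le2^s,\qquad2\le m\le s\le q,\qquad2mq\le2^\lambda,\qquad2^{-\lambda}\le\rho\le\frac{\sqrt s}{150\,mq\,\lambda^2}.\tag{7}$$
They are proved in Sections 4.4 and 4.5.

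**Lemma 4.5.** *There is an absolute constant $C_0$ with the following property. Assume (7), and suppose that $\rho$ is good for $q$. Let $U$ be a $q$-query program, and let $V$ be a state with at most $(m-1)q$ queries. Then*
$$\big|\big(G_{U,V}(\zeta',\eta'),\,G_{U,V}(\zeta,\eta)\big)\big|\le e^{2k}$$
*whenever $|\zeta|\le\rho/4$ and $|\zeta'|,|\eta'|,|\eta|\le2^{-C_0\lambda}$.*

**Lemma 4.6.** *There is an absolute constant $C_1\ge1$ with the following property. If (7) holds and $\rho$ is good for $q$, then $\rho/(C_1m\lambda)$ is good for $mq$.*

### 4.2 Time-space tradeoff for collision finding

*Proof of Theorem 4.1.* We may assume $K\le M$ and $T\le\sqrt{KN}$, since otherwise the claim is trivial. Thus $T\le2^{\lambda/2}$. By increasing $C$, we may also assume that $\lambda$ is large. Take $V$ from Lemma 3.4, and set
$$m=\big\lceil2^{\sqrt{\lambda\log\lambda}}\big\rceil,\qquad s=\max\{m,\,K,\,\min(S+1,T)\},$$
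$$q_\ell=m^\ell s,\qquad\rho_\ell=\frac{\sqrt s}{150\,mq_\ell\,\lambda^2(C_1\lambda)^\ell}.$$
Let $L\ge0$ be least with $q_L\ge T$. Then $q_L\le mT$ and $L\le\sqrt{\lambda/\log\lambda}$. For large $\lambda$ we have $(C_1\lambda)^L\le m^2$ and $150\lambda^2\le m$. Consequently, for all $\ell\le L$,
$$\rho_\ell\ \ge\ \rho:=\frac{\sqrt s}{m^5T}\ \ge\ 2^{-\lambda},\qquad2q_\ell\le2^\lambda .$$

By Lemma 4.3, $\rho_0$ is good for $q_0$. If $L\ge1$, then $s<T$, so $s\ge S+1$. In that case (7) holds for $q_\ell,\rho_\ell$ whenever $\ell<L$. Applying Lemma 4.6 $L$ times shows that $\rho$ is good for $T$.

Put $r=\rho K/k$, so that $r\le\rho\le1$. Corollary 3.2(2) and Proposition 2.1 give $\|\mathcal R_\zeta[V]\|\le e^{2K}$ for $|\zeta|\le r$. By Cauchy's estimate, for every $j\le K$,
$$\big\|[\zeta^j]\mathcal R_\zeta[V]\big\|\le(e^2/r)^K=\big(9e^2\lambda m^5T\sqrt s/K\big)^K .$$
Since $s\le2m\max(S,K)$, Lemma 3.4 bounds the success probability by
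$$\big(m^{12}\,T^2\max(S,K)/(K^2N)\big)^K .\qquad∎$$

### 4.3 Few labels have large influence

In this section we prove Lemma 4.4. We split each difference into $O(\log T)$ pieces, as in real interpolation [BL76]. Every piece has both a pointwise bound and a mean square bound, and the product of the two is the same at every scale.

Fix $V=U_TO_T\cdots U_1O_1U_0v$ and labels $y_1,\dots,y_i$. For $J\subseteq[i]$, let
$$O^J_{t,x}=\Big(\prod_{l\in J}D_{(x,y_l)}\Big)O_{t,x}.$$
For disjoint sets $J$ and $F$,
$$O^J_{t,x}\Big(\omega+\sum_{l\in F}(x,y_l)\Big)=\sum_{F'\subseteq F}O_{t,x}^{J\cup F'}(\omega).\tag{8}$$

Take a path $\mathbf x\in[M]^T$ and sets $\Theta_1,\dots,\Theta_i\subseteq[T]$. We say that index $l$ *fires* at the times in $\Theta_l$, and that its *word* is $w_l=(x_t)_{t\in\Theta_l}$. Let $J_t$ be the set of indices firing at time $t$. Obtain $V_{\mathbf x,\Theta}$ from $V$ by replacing each $O_t$ with $O^{J_t}_{t,x_t}P_{x_t}$.

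A *probe* is a function from words over $[M]$ to $\mathbb R^M$. Define the multilinear expression
$$V\langle g_1,\dots,g_i\rangle=\sum_{\mathbf x,\Theta}V_{\mathbf x,\Theta}\otimes g_1(w_1)\otimes\cdots\otimes g_i(w_i).$$

For $0\le b\le\frac12$, let the probe $p_b$ vanish on the empty word. On a word that ends in $x$ and changes letter $c$ times, let its value be $(1-b)b^c|x\rangle$, where $0^0=1$. Put $r_b=p_b-p_0$.

By (8), adding the point $(x,y_l)$ amounts to letting $l$ fire at any subset of the times when the path is at $x$. Taking the difference removes the empty subset. Thus
$$\nabla_{\mathbf y}V=V\langle p_0,\dots,p_0\rangle .$$

**Claim 4.7.**

(a) *Give $p_0$ the cost $2T$, and give $p_b$ the cost $\sqrt{(1-b)/b}$ for $b>0$. For any $i$ such probes and all $\omega,\mathbf y$, the norm of $V\langle g_1,\dots,g_i\rangle$ is at most the product of the costs.*

(b) *Give $p_{1/2}$ the cost $1$, and give $r_b$ the cost $\sqrt{8b}$. For any $i$ such probes, $(\mathbf E_{\omega,\mathbf y}\|V\langle g_1,\dots,g_i\rangle\|^2)^{1/2}$ is at most $(T^iT^{\overline i})^{1/2}$ times the product of the costs.*

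*Proof.* We realize each probe using a register with basis $|0\rangle,|1\rangle,\dots,|M\rangle$. Let $\Pi$ delete the $|0\rangle$ component. For a probe with parameter $b$, let $n_x$ be the projection onto the unit vector $\sqrt{1-b}\,|x\rangle+\sqrt b\,|0\rangle$. These vectors have pairwise inner product $b$. Let $n_w$ apply the projections along the word $w$ in order. Put
$$\kappa_x=\sqrt b\,\big(\sqrt{1-b}\,|0\rangle-\sqrt b\,|x\rangle\big),$$
so that $\|\kappa_x\|=\sqrt b$ and $n_x\kappa_x=0$. Then
$$\begin{aligned}
p_b(w)&=\sqrt{(1-b)/b}\ \Pi n_w|0\rangle&&(b>0),\\
p_0(xw')&=\Pi n_{w'}|x\rangle&&(b=0),\\
r_b(w)&=\sum_{w=x^jw',\ j\ge1}\Pi n_{w'}\kappa_x .
\end{aligned}\tag{9}$$
The first two formulas are immediate. In the third, only the maximal $j$ contributes. Its contribution is $-b|x\rangle$ if $w'$ is empty, and $p_b(w)$ otherwise, as required.

An index using the first formula is present from the start, with its register in state $|0\rangle$. For each other index $l$, fix an *entry time* $\tau_l\in\Theta_l$. This is the time of the letter immediately preceding $w'$ in (9). We sum over the entry times at the end.

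Let $F_t=\{l:\tau_l=t\}$, and let $L_t$ be the set of indices present before time $t$. Define
$$Q_{t,x}(\omega)=\sum_{J\subseteq L_t}O^{J\cup F_t}_{t,x}(\omega)\otimes\prod_{l\in J}n_x^{(l)},$$
where $n^{(l)}_x$ acts on register $l$. These projections commute. By (8), on each of their joint eigenspaces $Q_{t,x}$ is a shift of $O^{F_t}_{t,x}$. Hence $\|Q_{t,x}\|\le2^{|F_t|}$. Also, $Q_{t,x}(\omega)=0$ if $F_t\ne\emptyset$ and $|\omega_x|\ge2$.

Let $\Psi_t$ be the sum over paths and firings in the first $t$ steps, consistent with the entry times, in which indices with $\tau_l>t$ do not fire. We omit the projections $\Pi$ and the scalar factors in (9) from $\Psi_t$. Thus $\|\Psi_0\|=1$.

In case (a), no index fires before its entry, so
$$\Psi_t(\omega)=U_t\sum_xQ_{t,x}(\omega)P_x\Psi_{t-1}(\omega)\otimes|x\rangle^{\otimes F_t}.$$
The summands are orthogonal, giving $\|\Psi_t\|\le2^{|F_t|}\|\Psi_{t-1}\|$. Each probe $p_0$ has $T$ possible entry times. Restoring the scalar factors proves (a).

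In case (b), an index entering at position $x$ may also have fired at any earlier visits to $x$. Summing over those firings using (8) gives
$$\Psi_t(\omega)=U_t\sum_xQ_{t,x}(\omega)P_x\Psi_{t-1}\Big(\omega+\sum_{l\in F_t}(x,y_l)\Big)\otimes\bigotimes_{l\in F_t}\kappa_x^{(l)} .$$
The function $\Psi_{t-1}$ does not depend on the labels $y_l$ with $l\in F_t$. Let $j=|F_t|$. If $j\ge1$, only positions with $|\omega_x|\le1$ contribute, so the falling factorial in (1) is at most $(j+1)!\le2^jj!$. Write $b_l$ for the parameter of index $l$. Orthogonality and (1) give
$$\mathbf E\|\Psi_t\|^2\le|F_t|!\prod_{l\in F_t}(8b_l)\cdot\mathbf E\|\Psi_{t-1}\|^2,$$
and this also holds when $F_t$ is empty.

If $n$ of the probes have the form $r_b$, then Cauchy–Schwarz gives
$$\sum_\tau\prod_t\sqrt{|F_t|!}\le T^{n/2}\Big(\sum_\tau\prod_t|F_t|!\Big)^{1/2}=(T^nT^{\overline n})^{1/2}.$$
Since $n\le i$, this proves (b). ∎

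*Proof of Lemma 4.4.* Let $R=\max(1,\lceil2\log T\rceil)$. Write $p_0=d_0+\dots+d_R$, where
$$d_0=p_{1/2},\qquad d_\ell=p_{2^{-\ell-1}}-p_{2^{-\ell}}\quad(1\le\ell<R),\qquad d_R=p_0-p_{2^{-R}}.$$
By multilinearity, the costs in Claim 4.7 add when probes are added or subtracted. The piece $d_0$ has cost $1$ in both parts. For $\ell\ge1$, the piece $d_\ell$ has cost at most $3\cdot2^{\ell/2}$ in (a). Written in terms of the probes $r_b$, it has cost at most $5\cdot2^{-\ell/2}$ in (b).

Since $\mathbf E\|f\|^4\le\sup\|f\|^2\cdot\mathbf E\|f\|^2$, every choice of pieces satisfies
$$\mathbf E\|V\langle d_{\ell_1},\dots,d_{\ell_i}\rangle\|^4\le15^{2i}\,T^iT^{\overline i}.$$
There are $(R+1)^i\le(2\log(2T))^i$ choices. The triangle inequality in $L_4$ completes the proof. ∎

**Corollary 4.8.** *Let $V',V$ be states with at most $T$ queries, and let $s\le T$. Multiply their values by taking the tensor product and contracting any chosen matching registers. If $|\zeta|\le\sqrt s/(150\,T\log^2(2T))$, then $\|\Xi_\zeta[V',V]\|\le2^s$.*

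*Proof.* Since $\xi\in\mathfrak h_0\oplus\mathfrak h_2$, the symbol factors as
$$\Xi_\zeta=\mathcal R_0(\chi'\circ\chi)\otimes\sum_i\frac{\zeta^i}{\sqrt{i!}}\,\xi^{\otimes i}.$$
Write $\xi_y=\mathsf C(\chi'_y\otimes\chi_y)$. The linear map $\mathsf C$ has two orthogonal components. One contracts the two position indices. The other sends a matrix to its quadratic form, and has norm at most $\sqrt2$.

Contracting indices between two tensors gives a tensor whose norm is at most the product of their norms. Summing over the $2^i$ components of $\mathsf C^{\otimes i}$ therefore yields
$$\|\mathsf C^{\otimes i}(\nabla_{\mathbf y}V'\,\nabla_{\mathbf y}V)\|^2\le3^i\|\nabla_{\mathbf y}V'\|^2\|\nabla_{\mathbf y}V\|^2 .$$
Put $u=10800\,T\log^4(2T)|\zeta|^2$, so that $u\le s/(2T)\le\frac12$. Rules (S1) and (S2), Corollary 3.2(1), Cauchy–Schwarz and Lemma 4.4 give
$$\|\Xi_\zeta[V',V]\|^2\le\sum_i\frac{(3|\zeta|^2)^i}{i!}\,\mathbf E\big[\|\nabla_{\mathbf y}V'\|^2\|\nabla_{\mathbf y}V\|^2\big]\le\sum_i\frac{T^{\overline i}}{i!}u^i=(1-u)^{-T}\le4^{uT}\le2^s.\quad∎$$

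### 4.4 A block grows slowly after a longer computation

The exchange identity handles Lemma 4.5 when $\zeta'=\eta'=\eta=0$. We treat nonzero values of these three parameters as a perturbation.

*Proof of Lemma 4.5.* By the maximum principle, we may fix $\zeta$ with $|\zeta|=\rho/4$. Let $\beta=(\zeta',\eta',\eta)$, and let $\Gamma$ be the pairing to be bounded. Using the definitions of $\mathcal R$ and $\pi$, write
$$\mathcal R_\eta(\chi)=e^\mu\,\mathsf e(h),\qquad\pi_{\zeta'}(\phi')\mathcal R_{\eta'}(\chi')=e^{\mu'}\mathsf e(h').$$
By (5) and (3), the symbol of $\Gamma$ is
$$\exp\Big(c_\zeta(\phi)+X(\beta)+\mathbf E_y\,e^{\zeta^2\sigma(\phi_y)}Y_y(\beta)\Big),\tag{10}$$
where
$$\begin{aligned}
X&=\mu+\mu'-\zeta^{-1}\mathbf E_y\big(h_y(0)+h'_y(0)\big),\\
Y_y&=\zeta^{-1}(h_y+h'_y)(\zeta\phi_y)+e^{-\zeta^2\sigma(\phi_y)}\big(h'_y,(\mathsf W_\zeta(\phi)h)_y\big).
\end{aligned}$$
Both are entire in $\beta,\phi',\chi',\phi,\chi$.

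*The perturbation is small.* For a scalar power series in $\phi',\chi',\phi,\chi$ with coefficients $g_\gamma$, put $\|g\|_*=\sum_\gamma|g_\gamma|2^{|\gamma|}$. This norm is submultiplicative.

Suppose first that the three entries of $\beta$ have modulus $1/M$. From the definitions, each of $h_y,h'_y$ is a sum of at most four terms $g\,e^{a\cdot z}$, where $\|g\|_*=O(M)$ and $\|a_x\|_*=O(1/M)$ for every $x$. Also $\|\mu\|_*,\|\mu'\|_*=O(M^2)$.

When we evaluate $Y_y$ using (2), the factor $e^{\zeta^2\sigma(\phi_y)}$ cancels. The remaining exponents have the forms
$$\zeta a\cdot\phi_y\qquad\text{and}\qquad a\cdot a'+\phi_y\cdot(aa'+\zeta a+\zeta a'),$$
and these have norm $O(1)$. Hence $\|X\|_*$ and $\|Y_y\|_*$ are $O(M^2/\rho)$.

Let $\Delta X=X(\beta)-X(0)$ and $\Delta Y_y=Y_y(\beta)-Y_y(0)$. If the entries of $\beta$ have modulus at most $\delta\le1/M$, the maximum principle and the Schwarz lemma bound these differences by $O(M^3\delta/\rho)$. Recall that $M,N,1/\rho\le2^\lambda$. Taking $\delta=2^{-C_0\lambda}$ for a large constant $C_0$ gives
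$$\|\Delta X\|_*,\ \|\Delta Y_y\|_*\le\epsilon:=\frac1{2\sqrt N}.\tag{11}$$

*Expanding around $\beta=0$.* Let $\mathsf a_y$ be the annihilation operator with $\mathsf a_y\mathsf e(h)=h_y(0)\mathsf e(h)$. It is associated with a vector of norm $\sqrt N$ in $\mathfrak h_0$. It therefore preserves the subspace with at most $j$ particles in $\mathfrak h_0$, and has norm at most $\sqrt{Nj}$ there. By (4), this subspace contains $[\zeta^j]\mathcal R_\zeta$. We always apply $\mathsf a_y$ to one such Taylor coefficient at a time. The definition of $\Phi_\zeta$ gives
$$e^{\zeta^2\sigma(\phi_y)}\,\mathcal R_\zeta(\phi)=(1+\zeta\mathsf a_y)\,\mathcal R_\zeta(\phi).$$

At $\beta=0$, Lemma 3.3 shows that (10) equals $(\Xi_\zeta(\phi'\circ\chi',\chi),\mathcal R_\zeta(\phi))$. For general $\beta$, it therefore equals
$$\sum_{n\ge0}\frac1{n!}\,\mathbf E_{y_1,\dots,y_n}\Big[e^{\Delta X}\prod_{l\le n}\Delta Y_{y_l}\Big]\Big(\Xi_\zeta(\phi'\circ\chi',\chi),\ \prod_{l\le n}(1+\zeta\mathsf a_{y_l})\,\mathcal R_\zeta(\phi)\Big).\tag{12}$$

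*Using the space bound.* Substitute $U,V,U,V$ for $\phi',\chi',\phi,\chi$. By (S1) and (11), the square bracket in (12) acts as a linear combination of shifts of these four functions. The absolute values of its coefficients sum to at most $e^\epsilon\epsilon^n$.

Fix one choice of shifts $U',V',\tilde U,\tilde V$. They are programs and states of the original lengths. Expand $\tilde V=\sum_a|a\rangle\otimes\tilde V_a$ over an orthonormal basis of $\mathsf A$. The pairing in (12) becomes
$$\sum_a\Big(\Xi_\zeta[U'V',\tilde V_a],\ \prod_{l\le n}(1+\zeta\mathsf a_{y_l})\,\mathcal R_\zeta\big[\tilde U|a\rangle\big]\Big),$$
where the environment of $\tilde V$ is contracted inside the first entry.

There are at most $2^s$ terms. Each first entry is a component of $\Xi_\zeta[U'V',\tilde V]$, so its norm is at most $2^s$ by Corollary 4.8 with $T=mq$. Each $\tilde U|a\rangle$ is a $q$-query state. Since $\rho$ is good for $q$, the $j$-th Taylor coefficient of its recording has norm at most $e^k\rho^{-j}$. It follows that
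$$|\Gamma|\le4^se^{\epsilon}\sum_{j\ge0}e^k4^{-j}\sum_{n\ge0}\frac{\epsilon^n(1+\sqrt{Nj})^n}{n!}\le4^se^{k+1}\sum_{j\ge0}\Big(\frac{\sqrt e}4\Big)^j\le e^{2k}.\qquad∎$$

### 4.5 Joining blocks

*Proof of Lemma 4.6.* Split an $mq$-query state into $m$ blocks of $q$ queries. Let $V_t$ be the state after $t$ blocks, and put $v_{t,n}=[\zeta^n]\mathcal R_\zeta[V_t]$. Set
$$C_2=2+2C_0,\qquad r=\frac{\rho}{8C_2m\lambda}\le1 .$$
Fix any integer $D\ge k$. We prove by induction on $t\le m$ that
$$\|v_{t,n}\|\le B_t\,r^{-n}\quad\text{for all }n\le D,\qquad\text{where }B_t=\big((D+1)e^{D/m}\big)^t.\tag{13}$$
The case $t=0$ holds because $V_0$ is constant.

Let $U$ be the next block, and expand $G_{U,V_t}(\zeta,\eta)=\sum_{j,n}G_{j,n}\zeta^j\eta^n$. The vectors $G_{j,n}$ are real. We claim that for $j+n\le D$,
$$\|G_{j,n}\|\le B_t\,e^{D/m}\,r^{-j-n}.\tag{14}$$
We may assume $\|G_{j,n}\|\ge1$, since otherwise (14) is immediate. Consider the entire function
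$$g(\zeta)=\big(G_{j,n},\ [\eta^n]G_{U,V_t}(\zeta,\eta)\big).$$
On the real axis, Corollary 3.2(4) and (13) give
$$|g|\le B:=\|G_{j,n}\|\,B_t\,r^{-n},$$
and $B\ge1$. On the disc $|\zeta|\le\rho/4$, Lemma 4.5 and Cauchy's estimate in $\zeta',\eta',\eta$ give
$$|g|\le e^{2k}\,2^{C_0\lambda(j+2n)}\le Be^{C_2\lambda D}.$$
By Proposition 2.1, $|g|\le Be^{D/m}$ for $|\zeta|\le r$. The coefficient of $\zeta^j$ in $g$ is $\|G_{j,n}\|^2$, so $\|G_{j,n}\|^2\le Be^{D/m}r^{-j}$. Dividing by $\|G_{j,n}\|$ proves (14).

By Corollary 3.2(3), $v_{t+1,n}=\sum_{j\le n}G_{j,n-j}$. This sum has at most $D+1$ terms, which proves (13) for $t+1$.

Since $D\ge9m\lambda$ and $m\le2^\lambda$, we have $m\ln(D+1)\le D$, and so $B_m\le e^{2D}$. The radius $r$ does not depend on $D$. Taking $D=\max(n,k)$ therefore shows that
$$\|v_{m,n}\|\le e^{2k+2n}r^{-n}\qquad\text{for every }n\ge0 .$$
Thus $\|\mathcal R_\zeta[V_m]\|\le2e^{2k}\le e^{3k}$ for $|\zeta|\le r/(2e^2)$. On the real axis this norm is $1$. A final application of Proposition 2.1 bounds it by $e^k$ for $|\zeta|\le r/(12e^2)$. The lemma follows with $C_1=96e^2C_2$. ∎

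## 5 Other time-space tradeoff lower bounds

### 5.1 Element distinctness

**Theorem 5.1.** *A bounded-error quantum algorithm with $T$ queries and $S$ qubits that decides whether $n$ values from $[n^2]$ are distinct satisfies*
$$T^2S\ge n^2\cdot2^{-O(\sqrt{\log n\log\log n})}.$$

*Proof.* Let $N=n^2-n$. A uniformly random $H:[n]\to[N]$ has a collision with probability at least $1-e^{-1/2}$. We use the decision algorithm to find one.

To test whether a union of two intervals contains a collision, replace $H(x)$ by $N+x$ outside the union. A query to this modified input costs $O(1)$ queries to $H$ and $O(\log n)$ extra qubits.

Maintain two intervals, possibly equal, whose union contains a collision. Initially both are $[n]$. In each round, halve both intervals and test all pairs of the resulting pieces. After $O(\log n)$ rounds both intervals are single positions, and they form a collision. Repeating every test $O(\log n)$ times makes the total error probability at most $1/3$.

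The procedure uses $O(T\log^2n)$ queries and $O(S)$ qubits. Apply Theorem 4.1 with $K=1$. ∎

### 5.2 Many collisions

Following [HM23], an algorithm *finds $K$ disjoint collisions* if every pair on its output tape is a collision and some $K$ of these pairs are disjoint. Hamoudi and Magniez conjectured that this requires $T^2S=\Omega(K^2N)$. They gave an algorithm that finds $K$ collisions with $T^2S=\tilde O(K^2N)$ for $S$ up to about $K^{2/3}N^{1/3}$. The exponential decay in Theorem 4.1 lets us use the Borodin–Cook argument.

**Theorem 5.2.** *Let $\Lambda$ be as in Theorem 4.1, and let $S\le N/(8\Lambda)$. Suppose that an algorithm with $T$ queries and $S$ qubits finds $K$ disjoint collisions of a uniformly random $H:[M]\to[N]$ with probability greater than $2^{-\min(K,S)}$. Then*
$$T^2S\ge\frac{K^2N}{128\,\Lambda}.$$

*Proof.* Suppose instead that $T<\frac K4\sqrt{N/(8\Lambda S)}$.

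If $K\le S$, pad the algorithm to $\max(T,K)\le K\sqrt{N/(8\Lambda S)}$ queries. Select $K$ disjoint pairs from its tape by a fixed rule. Theorem 4.1 bounds the success probability by $8^{-K}$, a contradiction.

If $K>S$, let $q=\lfloor\sqrt{SN/(8\Lambda)}\rfloor\ge S$. Then $T\le q\lfloor K/S\rfloor$. Cut the computation into at most $\lfloor K/S\rfloor$ blocks of $q$ queries. On a successful run, some block outputs only collisions, and at least $S$ of them are disjoint.

If a block starts from the maximally mixed state, Theorem 4.1 bounds the probability of this event by $8^{-S}$. For each $H$, the actual initial state of the block is at most $2^S$ times the maximally mixed state in the positive semidefinite order. There are at most $K\le M\le2^S$ blocks. The success probability is therefore at most $2^S\cdot2^S\cdot8^{-S}=2^{-S}$, again a contradiction. ∎

**Remark 5.3.** The subpolynomial factor $\Lambda$ comes from balancing a loss of $O(\lambda)$ at each scale against a single loss of $m^{O(1)}$. We do not know whether it can be made polylogarithmic. Our collision bounds concern uniformly random functions. They do not address the promise problem of distinguishing one-to-one from exactly two-to-one functions.

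## Discussion of LLM use

The text and proofs of this paper were produced by a language model. They have not been refereed or checked in a proof assistant.
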